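# Empirical Bayes Learns a Nonstationary Kernel From One Sample Path at the Minimax Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marginal likelihood is widely used to fit kernels whose hyperparameters are functions, but its fixed-domain theory concerns a few scalar parameters. We study Matérn-like fields on the $d$-dimensional torus with covariance $(I-\nabla\cdot A\nabla)^{-s}$, and their Riemannian analogues. Both the matrix field $A$ and the regularity $s$ are unknown, and one realization is observed at $n$ scattered sites. We prove that empirical Bayes with a dimension penalty recovers a $\beta$-Hölder field $A$ at the rate $N^{-\beta/(2\beta+d)}$, where $N=n$ for exact data and $N=n^{d/(2s)}$ for noisy data. The method adapts to every $\beta$ above a base regularity, and no estimator or design attains a better rate. When $s$ is unknown, our bound loses a logarithm for one scalar, the overall scale of $A$. Regression with the learned kernel is asymptotically as accurate as regression with the true one. The main step is a stability estimate that bounds the $L^2$ distance between coefficient fields by the information distance between their kernel matrices.

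## 1. Introduction

### 1.1. Background and Context

The kernel in Gaussian process regression (GPR) is usually selected by empirical Bayes (EB), that is, by maximizing the marginal likelihood. Chen, Owhadi and Stuart [COS21] proved that EB recovers the regularity of a stationary Matérn-like field from exact values on a lattice. They also experimented with variable-coefficient operators, and argued that the whole kernel should be regarded as the hyperparameter.

This is how EB is used in nonstationary spatial statistics [FLSR15] and in deep kernel learning [WHSX16]. The unknown is then a function, while the data are still one strongly dependent sample on a bounded domain. This paper gives a theory for that setting.

### 1.2. Gaussian Process Regression and Empirical Bayes

We observe
$$y_i=u^\dagger(x_i)+\sigma\zeta_i,\qquad 1\le i\le n,$$
at distinct sites $\mathcal X=(x_1,\dots,x_n)$. The $\zeta_i$ are independent standard normal variables, independent of $u^\dagger$. The noise level $\sigma\ge0$ is fixed and known.

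For a kernel $K_\theta(x,x')$, we write $K_\theta$ for its Gram matrix on $\mathcal X$ and put $\Sigma_\theta=K_\theta+\sigma^2I$. The GPR solution and the EB loss are
$$u(\cdot,\theta)=K_\theta(\cdot,\mathcal X)\Sigma_\theta^{-1}y,\qquad \mathsf L(\theta)=y^{\mathsf T}\Sigma_\theta^{-1}y+\log\det\Sigma_\theta .$$
Three questions arise when $\theta$ is infinite dimensional.

1. Does minimizing $\mathsf L$ recover $\theta$ from one realization?
2. What is the best possible rate, and does EB attain it?
3. Does learning the kernel harm the regression?

### 1.3. Our Contributions

**1.3.1. Consistency and Optimal Rates.** We take $\theta=(A,s)$, where $A$ is the coefficient field of an elliptic operator and $s$ is the power of that operator. Theorem 2.2 gives the convergence rate of the global minimizer of a penalized EB loss. It holds in every dimension, with or without noise, for lattice, quasi-uniform and random designs. Theorem 2.3 gives the matching lower bound for every design.

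**1.3.2. Regression and Posterior Contraction.** Theorem 3.1 shows that the mean squared error of GPR with the learned kernel is $1+o(1)$ times that with the true kernel. Theorem 3.2 gives a contraction rate for a fully Bayesian version of the method.

### 1.4. Literature Review

**1.4.1. Stationary Kernels.** Fixed-domain likelihood theory is discussed in [Ste99]. After [COS21], likelihood estimation of the regularity was studied for deterministic functions [Kar23], on the circle [Pet25], and on manifolds with quasi-uniform sites [KKM25]. Simas and Wallin [SW26] prove joint asymptotic normality for scale and regularity on grids. Loh, Sun and Wen [LSW21] treat irregular sites by quadratic variations. The effective sample size $n^{d/(2s)}$ for noisy data appears in [TZB21]. In all of these works the parameter is finite dimensional.

**1.4.2. Nonstationary Kernels.** Our model comes from the stochastic PDE approach of [LRL11, FLSR15]. Bolin and Kirchner [BK23] characterize equivalence of such Gaussian measures, and optimality of prediction under a fixed misspecified operator.

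For estimation from one realization, the closest result is that of Anderes and Chatterjee [AC09]. They use quadratic variations to estimate consistently a deformation of a nondifferentiable isotropic planar field from exact gridded data. Local likelihood methods are proposed in [AS08, AS11]. For $d=s=1$, our rates agree with those for volatility estimation without and with noise [Hof99, MS10]. Related problems are nonparametric Whittle estimation for locally stationary time series [DP06] and diffusivity estimation for the stochastic heat equation [AR21].

We know of no earlier consistency or rate theorem for the exact marginal likelihood of a spatial field with an unknown coefficient function.

**1.4.3. Sources of the Techniques.** Pairing a continuity estimate with a stability estimate is standard in statistical inverse problems [Nic23]. Our penalization and chaining follow the scheme of [BBM99]. Test vectors with vanishing moments come from the quadratic variation literature. We also use double operator integrals [BS03], Peetre's maximal function [Tri83], and classical parabolic estimates [LSU68]. The new analytic results are Propositions 2.6, 2.9 and 2.11.

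### 1.5. Organization

Section 2 presents the model, the main theorems and the structure of their proofs. Section 3 treats regression and the posterior. Section 4 concludes, and Section 5 contains the deferred proofs.

## 2. Kernel Learning for the Nonstationary Matérn-like Model

### 2.1. The Model

**2.1.1. The Physical Domain.** Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. We write $\|\cdot\|_r$ for the norm of the Sobolev space $\mathcal H^r$, so that $\|\cdot\|_0$ is the $L^2$ norm. The duality pairing is $[\cdot,\cdot]$ and the supremum norm is $\|\cdot\|_\infty$. Hölder norms are normalized so that $\|I\|_{C^r}=1$.

Fix $S=[s_-,s_+]$ with $d/2<s_-\le s_+$. The choice $s_-=s_+$ means that the regularity is known. Fix also $R>2$ and a non-integer $\rho>\max(1,s_+-1)$. Define
$$\mathcal A(R)=\{A:\mathbb T^d\to\mathbb R^{d\times d}_{\rm sym}:\ R^{-1}I\preceq A\preceq RI,\ \|A\|_{C^\rho}\le R\},$$
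and put $\mathcal A=\mathcal A(R)$ and $\Theta=\mathcal A\times S$. These sets are convex.

**2.1.2. The Kernel.** Fix $\gamma\in\{0,1/2\}$. For $A\in\mathcal A$, let $w=(\det A)^{-\gamma}$ and
$$L=L_A=I-w^{-1}\nabla\cdot(wA\nabla).$$
This operator is self-adjoint on $L^2(w\,dx)$. Let $e_j$ be its orthonormal eigenfunctions, with eigenvalues $1=\lambda_1\le\lambda_2\le\cdots$. For $\theta=(A,s)$, set
$$K_\theta(x,x')=\sum_j\lambda_j^{-s}e_j(x)e_j(x').$$

For $\gamma=0$ the covariance operator is $(I-\nabla\cdot A\nabla)^{-s}$. For $\gamma=1/2$ we obtain the Matérn kernel of the Riemannian metric $A^{-1}$. Kernels warped by a diffeomorphism [SG92] are special cases in which this metric is flat.

### 2.2. The Learning Problem

**2.2.1. The Ground Truth.** We assume $u^\dagger\sim\mathcal{GP}(0,K_{\theta^\dagger})$, where $\theta^\dagger=(A^\dagger,s^\dagger)$, $s^\dagger\in S$, and $A^\dagger$ belongs to
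$$\mathcal F(\beta,R')=\{A\in\mathcal A(R/2):\|A\|_{C^\beta}\le R'\}$$
for some unknown $\beta>\rho$ and $R'>1$. The effective sample size and the target rate are
$$N_s=\begin{cases}n,&\sigma=0,\\ n^{d/(2s)},&\sigma>0,\end{cases}\qquad N=N_{s^\dagger},\qquad \varepsilon_n=N^{-\beta/(2\beta+d)}.$$

**2.2.2. The Scattered Data.** The sites may depend on $n$. Given $c_0>0$, call a dyadic cube $Q$ *occupied* if it contains at least $c_0n|Q|$ sites.

**Assumption 2.1.** There is $c_0>0$ with the following properties.

1. For large $n$, the sites are at distance at least $n^{-1/c_0}$ from each other.
2. For every $\eta>0$ there is $M$ such that the following holds for large $n$. If a dyadic cube of volume at least $(\log n)^2/n$ is split into equal dyadic cubes of volume at least $M/n$, then at most a fraction $\eta$ of them are unoccupied.

Lattices and quasi-uniform designs satisfy this assumption. So, almost surely, do independent sites drawn from a density bounded above and away from zero (Subsection 5.1). We condition on the sites throughout.

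**2.2.3. The EB Estimator.** For an integer $k\ge1$, let $\mathcal A_k$ consist of those $A\in\mathcal A$ that are trigonometric polynomials of degree at most $k$ in each variable. Put
$$\Theta_k=\mathcal A_k\times\{s\in S:k^{2\rho+d}\le N_s\}.$$
The estimator $\hat\theta=(\hat A,\hat s)$ is any measurable solution of
$$(\hat k,\hat\theta)\in\operatorname*{argmin}_{k\ge1,\ \theta\in\Theta_k}\ \mathsf L(\theta)+\Lambda k^d. \tag{2.1}$$
The penalty is of the order of the number of parameters.

### 2.3. Consistency and Optimality

**2.3.1. Main Theorems.** Write $\operatorname{sh}(A)=A/\int\operatorname{tr}A\,dx$ for the *shape* of $A$. It determines $A$ up to one constant factor.

**Theorem 2.2.** *Let Assumption 2.1 hold. There is $\Lambda_0$, independent of $\beta$ and $R'$, with the following property. For all $\Lambda\ge\Lambda_0$, $\beta>\rho$ and $R'>1$ there are $C$ and $n_0$ such that, for $n\ge n_0$ and every $\theta^\dagger\in\mathcal F(\beta,R')\times S$,*
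$$|\hat s-s^\dagger|+\|\operatorname{sh}(\hat A)-\operatorname{sh}(A^\dagger)\|_0\le C\varepsilon_n,\qquad \|\hat A-A^\dagger\|_0\le C\big(\varepsilon_n+|\hat s-s^\dagger|\log n\big)$$
*with probability at least $1-C\exp(-N\varepsilon_n^2)$. In particular, $\|\hat A-A^\dagger\|_0\le C\varepsilon_n$ when the regularity is known.*

**Theorem 2.3.** *Fix $s^\dagger\in S$, $\beta>\rho$ and $R'>1$. There is $c>0$ such that, for large $n$, any $n$ distinct sites and any estimator $\tilde A$,*
$$\sup_{A^\dagger\in\mathcal F(\beta,R')}\mathbb P\big(\|\tilde A-A^\dagger\|_0\ge c\varepsilon_n\big)\ge\tfrac12 .$$
*The same holds for the estimation of $\operatorname{sh}(A^\dagger)$.*

Thus the minimax rate is $n^{-\beta/(2\beta+d)}$ for exact data and $n^{-\beta d/(2s^\dagger(2\beta+d))}$ for noisy data.

**Remark 2.4.** A constant amplitude can be absorbed into $A$, at the price of replacing $I$ by some $\tau^2I$ in $L_A$. For $d\le3$ we have $\sum_j\lambda_j^{-2}<\infty$, so by Kakutani's theorem all $\tau>0$ give equivalent Gaussian measures. In these dimensions the error bounds of Theorem 2.2 therefore hold, with probability tending to one, for any true amplitude and any true $\tau$.

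**2.3.2. Proof Strategy.** A coarse argument first confines $\hat s$ to within $O(1/\log n)$ of $s^\dagger$. In that region the expected excess loss is comparable to a squared Frobenius distance between whitened covariance matrices. We bound this distance from above by operator theory, and from below by testing against local combinations of the data.

The lower bound is the main difficulty. Freezing $A$ at the sampling scale causes an error that can exceed $\varepsilon_n$. We therefore freeze the *derivative* of the covariance with respect to $A$, which makes the error proportional to the local size of the perturbation. The resulting stability estimate also controls the local entropy of the model. This is why no logarithm appears in the penalty or in $\varepsilon_n$.

**2.3.3. Notations.** Constants in $\lesssim$ and $\simeq$ may depend on $d,\gamma,S,\rho,R,\sigma$, on Assumption 2.1, and on fixed test functions. They do not depend on $n$, on the scales $k$ and $h$, or on points of $\Theta$. In Subsection 2.4 and Propositions 2.10–2.12 they are also independent of $\beta,R',\Lambda$. We always take $n$ large. The Frobenius (Hilbert–Schmidt) and operator norms are $\|\cdot\|_F$ and $\|\cdot\|_{\rm op}$. A dot denotes the derivative along a segment in $\Theta$.

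### 2.4. Toolkit: Perturbation and Localization

**2.4.1. Perturbation of the Covariance.** Let $\mathsf Ev=v(\mathcal X)$, so that $\mathsf E^*c=\sum_ic_i\delta_{x_i}$. Define
$$G_\theta f=\sum_j\lambda_j^{-s/2}[f,e_j]e_j,\qquad Z_\theta=G_\theta\mathsf E^*\Sigma_\theta^{-1/2}:\mathbb R^n\to L^2(w\,dx).$$
The covariance operator is $C_\theta=L^{-s/2}G_\theta$. Moreover,
$$Z_\theta^*=\Sigma_\theta^{-1/2}\mathsf EL^{-s/2},\qquad Z_\theta^*Z_\theta=K_\theta\Sigma_\theta^{-1}\preceq I.$$

**Lemma 2.5.** *Locally uniformly in $r\in[0,\rho+1)$, we have $\|L^{r/2}v\|_0\simeq\|v\|_r$. Also $\lambda_j\simeq j^{2/d}$ and $\|G_\theta f\|_0\simeq\|f\|_{-s}$. For any distinct sites,*
$$c^{\mathsf T}K_\theta c\simeq\|\mathsf E^*c\|_{-s}^2,\qquad \|Z_\theta\|_F^2=\operatorname{tr}(K_\theta\Sigma_\theta^{-1})\lesssim N_s .$$

Fix a non-integer $\rho'$ with $\max(1,s_+-1)<\rho'<\rho$. We measure a direction $(H,\dot s)$ in parameter space by
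$$\mathsf b=\|H\|_{C^{\rho'}}+|\dot s|\log n,\qquad \mathsf e_k=\|H\|_\infty+k^{-\rho}\|H\|_{C^\rho}+|\dot s|\log n .$$

**Proposition 2.6** (Continuity). *In the direction $(H,\dot s)$ we have $\dot C_\theta=L^{-s/2}TG_\theta$ on finite measures, where $T$ is symmetric. For all $c\in\mathbb R^n$ and $k\ge1$,*
$$\|TZ_\theta c\|_0\lesssim\mathsf b\,\|Z_\theta c\|_0,\qquad \|TZ_\theta\|_F\lesssim\big(N_s^{1/2}+k^{\rho+d/2}\big)\,\mathsf e_k .$$
*If $\dot s=0$, these bounds hold for any distinct sites.*

It follows that $\dot K_\theta=\Sigma_\theta^{1/2}Z_\theta^*TZ_\theta\Sigma_\theta^{1/2}$, and hence
$$|c^{\mathsf T}\dot K_\theta c|\lesssim\mathsf b\,c^{\mathsf T}K_\theta c,\qquad K_\theta\preceq e^{C\mathsf b(\theta-\theta')}K_{\theta'}. \tag{2.2}$$

**2.4.2. Local Test Vectors.** Fix an integer $m>\rho+1$, and let $\mathcal P$ be the polynomials of degree at most $m$. Let $\Phi$ be the set of nonzero real $\phi\in C_c^\infty((0,1)^d)$ orthogonal to $\mathcal P$.

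Let $J$ be a power of two. A dyadic cube $Q=x_Q+h[0,1)^d$ is *good* if all its subcubes of side $h/J$ are occupied. Suppose $nh^d$ exceeds a large constant depending on $J$. Assumption 2.1 with $\eta=J^{-d}/2$ then gives:

> **(G)** In every dyadic cube of volume at least $\max(h^d,(\log n)^2/n)$, at least half of the cubes of side $h$ are good.

Rescale a good cube $Q$ to $[0,1)^d$. Let $\mu_Q$ be the probability measure that spreads mass $J^{-d}$ evenly over the sites in each subcube. For $\phi\in\Phi$, let $\pi$ be the $L^2(\mu_Q)$ projection of $\phi$ onto $\mathcal P$, and set
$$f_{Q,\phi}=(\phi-\pi)\mu_Q .$$
This signed measure annihilates $\mathcal P$. Let $c_{Q,\phi}\in\mathbb R^n$ be its vector of weights, extended by zero to the sites outside $Q$.

**Lemma 2.7.** *Fix $\phi\in\Phi$ and a sufficiently large $J$. If $c=\sum_Qa_Qc_{Q,\phi}$, summed over the good cubes of side $h$, then for all $\theta\in\Theta$,*
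$$c^{\mathsf T}K_\theta c\simeq h^{2s-d}|a|^2,\qquad |c|^2\lesssim|a|^2/(nh^d).$$

Let $f$ be a signed measure on $[0,1]^d$ that annihilates $\mathcal P$, and let $B\succ0$ be a constant matrix. The *frozen variance* of $f$ is
$$V_f(B,s)=(2\pi)^{-d}(\det B)^\gamma\int_{\mathbb R^d}|\hat f(\xi)|^2(\xi^{\mathsf T}B\xi)^{-s}\,d\xi .$$
It satisfies $V_f(\kappa B,s)=\kappa^{\gamma d-s}V_f(B,s)$. Finitely many frozen variances determine $(B,s)$ stably.

**Lemma 2.8.** *Let $\mathcal B$ be a compact convex subset of $\{B\succ0\}\times S$. There is a finite set $\Phi_0\subset\Phi$ such that, for large $J$, every good cube $Q$ and all $(B,s),(B',s')\in\mathcal B$,*
$$|B-B'|+|s-s'|\lesssim\max_{\phi\in\Phi_0}\big|V_{f_{Q,\phi}}(B,s)-V_{f_{Q,\phi}}(B',s')\big| .$$

**2.4.3. Freezing the Derivative.** For a trigonometric polynomial $H$ of degree at most $k$, define
$$H^\sharp(x)=\sup_z|H(z)|(1+k|z-x|)^{-d}.$$
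Then, for each fixed $j\ge0$,
$$|\nabla^jH(z)|\lesssim k^j(1+k|z-x|)^dH^\sharp(x),\qquad \|H^\sharp\|_0\lesssim\|H\|_0 . \tag{2.3}$$
To see this, write $H=H*k^d\psi(k\cdot)$ with a fixed Schwartz function $\psi$. Differentiation gives the first bound. Cauchy–Schwarz gives $(H^\sharp)^2\lesssim|H|^2*k^d(1+k|\cdot|)^{-2d}$, which implies the second.

Let $p_t(x,x')$ be the symmetric kernel of $e^{-t(L-I)}$ with respect to $w\,dx$. Then
$$K_\theta(x,x')=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-t}p_t(x,x')\,dt . \tag{2.4}$$

**Proposition 2.9** (Freezing). *Let $f$ be a signed measure on $[0,1]^d$ that annihilates $\mathcal P$ and has total variation $\lesssim1$. Let $f_h$ be its image under $x\mapsto x_0+hx$. Put*
$$U(\theta)=\frac1{\Gamma(s)}\int_0^{k^{-2}}t^{s-1}e^{-t}[f_h\otimes f_h,p_t]\,dt,\qquad U^0(\theta)=h^{2s-d}V_f(A(x_0),s).$$
*There is $\alpha>0$ such that, if $kh$ is sufficiently small and $H$ has degree at most $k$, the derivatives in the direction $(H,\dot s)$ satisfy*
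$$|\dot U-\dot U^0|\lesssim(kh)^\alpha h^{2s-d}\big(H^\sharp(x_0)+|\dot s|\log(1/h)\big).$$

These five results are proved in Subsections 5.2–5.6.

### 2.5. Proof for the Empirical Bayes Estimator

The proof rests on three propositions, which are proved in Subsections 5.7–5.9.

**Proposition 2.10** (Localization of the regularity). *There are $M_0,c>0$ such that, with probability at least $1-e^{-cN}$, every $\theta\in\Theta$ with $|s-s^\dagger|\ge M_0/\log n$ satisfies $\mathsf L(\theta)\ge\mathsf L(\theta^\dagger)+cN$.*

Let $S_0=\{s\in S:|s-s^\dagger|\le M_0/\log n\}$. On this set $N_s\simeq N$. Call $k$ *admissible* if $k^{2\rho+d}\le\max_{s\in S_0}N_s$. Define
$$\Sigma=\Sigma_{\theta^\dagger},\qquad W_\theta=\Sigma^{-1/2}\Sigma_\theta\Sigma^{-1/2},\qquad \mathsf d(\theta)=\|W_\theta-I\|_F .$$
By (2.2), $C^{-1}I\preceq W_\theta\preceq CI$ on $\mathcal A\times S_0$. Integrating Proposition 2.6 along a segment in this set gives, for admissible $k$,
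$$\|W_\theta-W_{\theta'}\|_F\lesssim N^{1/2}\mathsf e_k(\theta-\theta'),\qquad \|W_\theta-W_{\theta'}\|_{\rm op}\lesssim(N/k^d)^{1/2}\mathsf e_k(\theta-\theta'). \tag{2.5}$$
The second bound uses $\mathsf b\lesssim k^\rho\mathsf e_k$. The next result is a converse to the first.

**Proposition 2.11** (Stability). *There is a function $\kappa$ on $S_0$ with $\kappa\simeq1$, $\kappa(s^\dagger)=1$ and $|\kappa'|\lesssim\log n$ such that, for all admissible $k$, all $A,A'\in\mathcal A_k$ and all $s\in S_0$,*
$$N\big(\|\kappa(s)A-A'\|_0^2+|s-s^\dagger|^2\big)\lesssim\|W_{(A,s)}-W_{(A',s^\dagger)}\|_F^2+k^d .$$

**Proposition 2.12** (Bounds on the loss). *Let $k$ be admissible with $k^d\ge\log n$. Suppose that $\mathsf d(A_*,s^\dagger)^2\le k^d$ for some $A_*\in\mathcal A_k$. Then, with probability at least $1-Ce^{-k^d}$, all $\theta\in\mathcal A_k\times S_0$ satisfy*
$$c\,\mathsf d(\theta)^2-C_1k^d\le\mathsf L(\theta)-\mathsf L(\theta^\dagger)\le C_1\big(\mathsf d(\theta)^2+k^d\big).$$

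*Proof of Theorem 2.2.* Take $\Lambda_0=2C_1$. From now on constants may depend on $\beta,R',\Lambda$.

Let $k_*=\lceil C_2N^{1/(2\beta+d)}\rceil$ with $C_2\ge1$. Let $A_*$ be a de la Vallée Poussin mean of $A^\dagger$ of degree at most $k_*$, and put $\theta_*=(A_*,s^\dagger)$. Jackson's inequality gives
$$\mathsf e_{k_*}(\theta_*-\theta^\dagger)\lesssim k_*^{-\beta}.$$
Since $\beta>\rho$, we have $\theta_*\in\Theta_{k_*}$ for large $n$. By (2.5), $\mathsf d(\theta_*)^2\lesssim Nk_*^{-2\beta}$. We fix $C_2$ so large that $\mathsf d(\theta_*)^2\le k_*^d$.

Apply Proposition 2.10, and apply Proposition 2.12 for every admissible $k\ge k_*$. All conclusions hold together with probability at least $1-Ce^{-k_*^d}$, and $k_*^d\ge N\varepsilon_n^2$. On this event, for all $k$ and all $\theta\in\Theta_k$,
$$\mathsf L(\theta)+\Lambda k^d-\mathsf L(\theta^\dagger)\ge\begin{cases}cN,&s\notin S_0,\\ c\,\mathsf d(\theta)^2+C_1k^d-C_1k_*^d,&s\in S_0.\end{cases} \tag{2.6}$$
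For $k<k_*$ we have used $\mathcal A_k\subset\mathcal A_{k_*}$.

At $(k_*,\theta_*)$ the left side of (2.6) is $O(k_*^d)=o(N)$. Therefore $\hat s\in S_0$ and $\mathsf d(\hat\theta)^2+\hat k^d\lesssim k_*^d$. Proposition 2.11, with degree $\max(\hat k,k_*)$ and $A'=A_*$, now yields
$$\|\kappa(\hat s)\hat A-A^\dagger\|_0+|\hat s-s^\dagger|\lesssim(k_*^d/N)^{1/2}+k_*^{-\beta}\lesssim\varepsilon_n .$$
The map $\operatorname{sh}$ is scale invariant, and it is Lipschitz in $L^2$ on uniformly elliptic fields. Also $|\kappa(\hat s)-1|\lesssim|\hat s-s^\dagger|\log n$. Both claims follow. ∎

### 2.6. Proof of the Lower Bound

*Proof of Theorem 2.3.* Take an even $k\simeq N^{1/(2\beta+d)}$ and a nonzero $\chi\in C_c^\infty((0,1)^d)$. Let $j$ index the $k^d/2$ grid cubes of side $1/k$ in one half of the torus. For $\omega\in\{0,1\}^{k^d/2}$, put
$$A_\omega(x)=\Big(1+ak^{-\beta}\sum_j\omega_j\chi(kx-j)\Big)I .$$
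For small $a>0$ these fields lie in $\mathcal F(\beta,R')$. By the Varshamov–Gilbert lemma, at least $e^{ck^d}$ of them have pairwise $L^2$ distances $\gtrsim ak^{-\beta}$.

Their shapes are separated to the same order. Indeed, all the fields equal $I$ on the other half of the torus, so the distance between two shapes controls the difference of their normalizing constants.

Let $P_\omega$ be the law of $y$, and define $W$ relative to $(I,s^\dagger)$. Since $s$ is fixed, (2.2) and (2.5) hold for any distinct sites. Hence
$$\mathrm{KL}(P_\omega\|P_0)=\tfrac12\operatorname{tr}(W-I-\log W)\lesssim\|W-I\|_F^2\lesssim Na^2k^{-2\beta}\lesssim a^2k^d .$$
By Fano's inequality [Tsy09], every test between the selected hypotheses errs with average probability at least $1-(Ca^2k^d+\log2)/(ck^d)$. This exceeds $1/2$ for small $a$ and large $n$. ∎

## 3. Regression and the Fully Bayesian Approach

### 3.1. Regression with the Learned Kernel

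The GPR solution with the true kernel minimizes the mean squared error among all functions of the data. EB attains this minimum asymptotically, although it uses the same data to learn the kernel and to predict.

**Theorem 3.1.** *In the setting of Theorem 2.2 there is $\alpha'>0$ such that, with probability tending to one,*
$$\mathbb E\big[\|u^\dagger-u(\cdot,\hat\theta)\|_0^2\,\big|\,y\big]\le(1+n^{-\alpha'})\,\mathbb E\|u^\dagger-u(\cdot,\theta^\dagger)\|_0^2 .$$

The proof is in Subsection 5.10.

### 3.2. Posterior Contraction

Consider the following prior. Draw $k$ with probability proportional to $e^{-\Lambda k^d/2}$ among those with $\Theta_k\ne\emptyset$. Then draw $\theta$ uniformly from the finite-dimensional convex set $\Theta_k$.

**Theorem 3.2.** *In the setting of Theorem 2.2, consider the set of $(A,s)$ that satisfy its two error bounds with $\varepsilon_n$ replaced by $\varepsilon_n\sqrt{\log n}$ and with $C$ large enough. The posterior mass of this set tends to one in probability.*

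*Proof.* Work on the event used for (2.6). With respect to the sum of the uniform laws on the sets $\Theta_k$, the unnormalized posterior density is
$$\exp\{-(\mathsf L(\theta)+\Lambda k^d-\mathsf L(\theta^\dagger))/2\}.$$
The set $\theta_*+n^{-1}(\Theta_{k_*}-\theta_*)$ has uniform measure at least $n^{-Ck_*^d}$, and on it $\mathsf d^2\lesssim k_*^d$ by (2.5). By Proposition 2.12, the normalizing constant is therefore at least $\exp(-Ck_*^d\log n)$.

There are at most $n$ values of $k$, and $k_*^d\log n=o(N)$. So (2.6) shows that the posterior concentrates on $\{s\in S_0,\ \mathsf d(\theta)^2+k^d\le C'k_*^d\log n\}$ for large $C'$. We conclude by Proposition 2.11, as in the proof of Theorem 2.2. ∎

## 4. Concluding Remarks

For this model, learning the kernel from one sample path has the same minimax rate as nonparametric regression with $N$ independent observations. Penalized marginal likelihood attains that rate adaptively, with no first-order loss in prediction.

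The results have several limits. They concern the torus, a known noise level and the global minimizer of (2.1), and the constant $\Lambda_0$ is not explicit. The condition $\rho>\max(1,s_+-1)$ keeps the Cameron–Martin space equal to $\mathcal H^s$, but it excludes the discontinuous conductivities studied numerically in [COS21]. We do not claim that the rate for $\hat s$, or the resulting logarithm for the scale of $A$, is sharp. Whether the kernel flow loss can learn a coefficient field is not addressed here.

## 5. Appendix: Proofs

### 5.1. Random Designs

Let the sampling density be bounded, and bounded below by $2c_0$, where $c_0\le d/4$. Two sites lie within $n^{-4/d}$ of each other with probability $O(n^{-2})$.

Suppose a cube $Q$ violates part 2 of Assumption 2.1. Then some union of its parts has volume at least $\eta|Q|$ and contains less than half its expected number of sites. For a given union, Chernoff's inequality bounds this probability by $\exp(-c_0\eta n|Q|/4)$. There are at most $2^{n|Q|/M}$ unions. For large $M$, the total is at most $\exp(-c_0\eta(\log n)^2/8)$.

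There are $O(n\log n)$ choices of cube and subdivision, so the Borel–Cantelli lemma applies. ∎

### 5.2. Proof of Lemma 2.5

We use the standard multiplier estimate [Tri83, §2.8]
$$\|Hv\|_r\lesssim\|H\|_{C^{r'}}\|v\|_r,\qquad |r|<r'. \tag{5.1}$$
The norm equivalence holds for $r=0,1$ by ellipticity, and so for $|r|\le1$ by duality and interpolation. Elliptic regularity with $C^\rho$ coefficients shows that $L:\mathcal H^{r+2}\to\mathcal H^r$ is an isomorphism for $-1\le r<\rho-1$, uniformly on $\mathcal A$. Induction gives the stated range.

The eigenvalue bounds follow from the min–max principle. Since $s<\rho+1$, duality gives $\|G_\theta f\|_0\simeq\|f\|_{-s}$, and hence the estimate for $c^{\mathsf T}K_\theta c$.

The trace equals $n$ when $\sigma=0$. For $\sigma>0$, use $K_\theta\preceq CK_{(I,s)}$ and split the Fourier series of $K_{(I,s)}$ at frequency $n^{1/(2s)}$. The low part has rank $O(N_s)$. The high part is positive semidefinite, with trace $O(n\cdot n^{(d-2s)/(2s)})=O(N_s)$. By Weyl's inequality, after removing $O(N_s)$ eigenvalues of $K_\theta$ the rest sum to $O(N_s)$. This proves the trace bound. ∎

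### 5.3. Proof of Proposition 2.6

*Step 1: the formula for $\dot s=0$.* Put $b=\dot w/w=-\gamma\operatorname{tr}(A^{-1}H)$. The derivative of $wL$ is
$$\mathsf Dv=wbv-\nabla\cdot\big(w(H+bA)\nabla v\big).$$
The operators $L_A$ have the common domain $\mathcal H^2$. We may therefore differentiate on $L^2$ the Dunford integral
$$C_\theta=\frac1{2\pi i}\int z^{-s}(zw-wL)^{-1}\,dz .$$
The result is $\dot C_\theta=L^{-s/2}TG_\theta$, where in the basis $(e_j)$
$$T_{jl}=(\lambda_j\lambda_l)^{s/2}\left(\frac{\lambda_j^{-s}-\lambda_l^{-s}}{\lambda_j-\lambda_l}[\mathsf De_l,e_j]-\frac{\lambda_j^{1-s}-\lambda_l^{1-s}}{\lambda_j-\lambda_l}[wbe_l,e_j]\right).$$
Divided differences at equal eigenvalues are read as derivatives. With $x=\log(\lambda_j/\lambda_l)$ and $\psi_s(x)=\sinh(sx/2)/\sinh(x/2)$, this becomes
$$T_{jl}=-\psi_s(x)(\lambda_j\lambda_l)^{-1/2}[\mathsf De_l,e_j]+\psi_{s-1}(x)[wbe_l,e_j].$$

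Choose $r$ with $\max(1,s_+-1)<r<\rho'$. The functions $\psi_s(x)/\cosh(rx/2)$ and $\psi_{s-1}(x)/\cosh(rx/2)$ are Schwartz, uniformly in $s\in S$. Writing them as Fourier integrals gives
$$T=\sum_{q=1}^2\int_{\mathbb R}L^{i\tau}(T_q+T_q^*)L^{-i\tau}\,\nu_q(d\tau), \tag{5.2}$$
where the $\nu_q$ have bounded total variation and
$$T_1=L^{(r-1)/2}w^{-1}\mathsf DL^{-(r+1)/2},\qquad T_2=L^{r/2}bL^{-r/2}.$$

*Step 2: the bounds for $\dot s=0$.* By Lemma 2.5 and (5.1), each $T_q$ is a finite sum of operators $Y_1\mathsf MY_2$. Here $\mathsf M$ is multiplication by an entry of $H$ on $\mathcal H^r$, and $Y_2:L^2\to\mathcal H^r$ and $Y_1:\mathcal H^r\to L^2$ are uniformly bounded. Hence $\|T\|_{\rm op}\lesssim\|H\|_{C^{\rho'}}$. By density, this uniform bound extends the formula for the derivative of $[f,C_\theta f']$ to all $f,f'\in\mathcal H^{-s}$.

The constant in (5.1) is uniform over tori of side $k\ge1$. Rescaling gives
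$$\|\mathsf Mv\|_r\lesssim\mathsf e_k\big(\|v\|_r+k^r\|v\|_0\big).$$
So $\mathsf M$ has norm $O(\mathsf e_k)$ on the Fourier modes of frequency above $k$. On the remaining $O(k^d)$ modes it has Frobenius norm $O(k^{d/2}k^\rho\mathsf e_k)$.

The operators $L^{i\tau}$ are unitary. By (5.2), $T$ is therefore the sum of an operator of norm $O(\mathsf e_k)$ and one of Frobenius norm $O(k^{\rho+d/2}\mathsf e_k)$. Since $\|Z_\theta\|_{\rm op}\le1$ and $\|Z_\theta\|_F^2\lesssim N_s$, the second bound follows.

*Step 3: the direction $s$.* Here $T=-\dot s\log L$. Let $g=G_\theta\mathsf E^*c$ and $\eta=(s_--d/2)/2$. Lemma 2.5 and Sobolev embedding give
$$\|L^{\eta/2}g\|_0\lesssim\|\mathsf E^*c\|_{\eta-s}\lesssim\sqrt n\,|c|.$$
Test $\mathsf E^*c$ against a sum of disjoint bumps of heights $c_i$ and radius $n^{-1/c_0}/2$. This gives $|c|\le n^C\|g\|_0$. Splitting the spectrum of $L$ at a sufficiently large power of $n$ now yields $\|(\log L)g\|_0\lesssim\log n\,\|g\|_0$. Both bounds follow. ∎

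### 5.4. Proof of Lemma 2.7

Integrals of $C^1$ functions against $\mu_Q$ and against Lebesgue measure differ by $O(1/J)$. For large $J$, the two $L^2$ norms are therefore equivalent on $\mathcal P$, and $\sup_{[0,1]^d}|\pi|=O(1/J)$. Thus $f_{Q,\phi}$ has a bounded density with respect to $\mu_Q$, and
$$|[f_{Q,\phi}-\phi,v]|\le C_\phi J^{-1}\|v\|_{C^1}. \tag{5.3}$$
Each atom of $\mu_Q$ has mass at most $(c_0nh^d)^{-1}$. This gives the bound on $|c|^2$.

Let $\operatorname{osc}_Q(v)=\inf_{\pi\in\mathcal P}\sup_Q|v-\pi|$. Summing over all dyadic cubes of side $h$, we have
$$\sum_Q\operatorname{osc}_Q(v)^2\lesssim h^{2s-d}\|v\|_s^2 . \tag{5.4}$$
To prove this, split $v$ at frequency $1/h$. For the low part, the Bramble–Hilbert lemma bounds the sum by $Ch^{2(m+1)-d}\|v\|_{m+1}^2$. For the high part, the rescaled Sobolev embedding gives $\sum_Q\sup_Q|v|^2\lesssim h^{-d}(\|v\|_0^2+h^{2s}\|v\|_s^2)$. Each bound implies (5.4) for the corresponding part.

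Since $f_{Q,\phi}$ annihilates $\mathcal P$, (5.4) gives $\|\mathsf E^*c\|_{-s}^2\lesssim h^{2s-d}|a|^2$. For the converse, take $v=\sum_Qa_Q\phi((\cdot-x_Q)/h)$. By (5.3), $[\mathsf E^*c,v]\gtrsim|a|^2$. By interpolation between integer orders, $\|v\|_s^2\lesssim h^{d-2s}|a|^2$. Lemma 2.5 completes the proof. ∎

### 5.5. Proof of Lemma 2.8

Take a nonzero real $\chi\in C_c^\infty((0,1)^d)$ and let $\phi_\omega=\Delta^m(\chi(x)\cos(\omega\cdot x))\in\Phi$. As $|\omega|\to\infty$, the function $|\hat\phi_\omega|^2$ concentrates near $\pm\omega$. Dominated convergence gives
$$\log V_{\phi_\omega}(B,s)=c_\omega+\gamma\log\det B-s\log(\omega^{\mathsf T}B\omega)+o(1)$$
in $C^1$ on $\mathcal B$, where $c_\omega$ does not depend on $(B,s)$.

Let $\omega\to\infty$ along rays. We see that the values $V_\phi(B,s)$, $\phi\in\Phi$, determine first $s$ and then $(\det B)^{-\gamma/s}B$. The map $B\mapsto(\det B)^{-\gamma/s}B$ is a diffeomorphism of the positive cone, because $\gamma d<s$. So the family $(V_\phi)$ separates points. The same argument applied to derivatives shows that no nonzero direction is annihilated by all the differentials $DV_\phi$.

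Consider the compact set of triples $(z,z',e)$ with $z,z'\in\mathcal B$, $|e|=1$ and $z-z'=|z-z'|e$. On it, the continuous functions
$$\int_0^1DV_\phi(z'+t(z-z'))\,e\,dt,\qquad\phi\in\Phi,$$
have no common zero. Hence, for some finite $\Phi_0$, their maximal modulus is bounded below.

Finally, $|\hat f_{Q,\phi}(\xi)|\le C_\phi\min(1,|\xi|^{m+1})$. By (5.3) and dominated convergence, $V_{f_{Q,\phi}}\to V_\phi$ in $C^1$ as $J\to\infty$, uniformly over good cubes. The lower bound therefore persists for large $J$. ∎

### 5.6. Proof of Proposition 2.9

By linearity we may treat the directions $H$ and $\dot s$ separately, and assume $H^\sharp(x_0)=1$. In Steps 1 and 2, dots refer to the direction $H$.

Let $v_t=[f_h\otimes f_h,p_t]$. Let $v_t^0$ be the same quantity for the heat kernel on $\mathbb R^d$ with the constant coefficient $A(x_0)$. Then $U^0=\Gamma(s)^{-1}\int_0^\infty t^{s-1}v_t^0\,dt$.

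In nondivergence form, the coefficients of $L-I$ are bounded in $C^{\rho-1}$. Put $a=\min(\rho-1,1/2)$ and $g_t(z,x)=t^{-d/2}e^{-c|z-x|^2/t}$. Levi's parametrix construction [LSU68, IV.11–13], followed by periodization, gives for $j=0,1$ and $t\le1$
$$|\nabla_z^jp_t(z,x)|\lesssim t^{-j/2}g_t(z,x),\qquad |\nabla_z^j(p_t-p_t^{A(x)})(z,x)|\lesssim t^{(a-j)/2}g_t(z,x). \tag{5.5}$$
Here $p^B$ denotes the kernel on the torus for the constant field $B$.

We have $\dot Lv=-w^{-1}\nabla\cdot(wH\nabla v)-A\nabla b\cdot\nabla v$, with $b$ as in Subsection 5.3. Duhamel's formula, applied to difference quotients, yields
$$\dot p_t(x,x')=-b(x')p_t(x,x')-\int_0^t\!\!\int_{\mathbb T^d}\big(H\nabla_zp_{t-r}(z,x)-p_{t-r}(z,x)A\nabla b\big)\cdot\nabla_zp_r(z,x')\,w\,dz\,dr . \tag{5.6}$$
By (2.3),
$$|H(z)|+|b(z)|+k^{-1}\big(|\nabla H(z)|+|\nabla b(z)|\big)\lesssim(1+k|z-x_0|)^d. \tag{5.7}$$

Let $t\le k^{-2}$ and $\ell=\max(h,\sqrt t)\le1/k$. For $x,x'$ within distance $O(\ell)$ of $x_0$, Gaussian convolution gives
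$$\int_0^t\!\!\int\frac{g_{t-r}(z,x)\,g_r(z,x')}{\sqrt{(t-r)r}}\Big(1+\frac{|z-x_0|}\ell\Big)^{d+1}dz\,dr\lesssim t^{-d/2}. \tag{5.8}$$
It follows from (5.5)–(5.8) that, for such $x,x'$,
$$|p_t(x,x')|+|\dot p_t(x,x')|\lesssim t^{-d/2}. \tag{5.9}$$

*Step 1: short times.* We claim that for $t\le k^{-2}$,
$$|e^{-t}v_t-v_t^0|+|e^{-t}\dot v_t-\dot v_t^0|\lesssim(k\ell)^at^{-d/2}. \tag{5.10}$$
Take $x,x'$ in the support of $f_h$, and make three changes in (5.6).

- Drop the term containing $\nabla b$. This costs $O(k\sqrt t\,t^{-d/2})$.
- Replace $H$, $w$ and $b$ by their values at $x_0$. By (5.7) and (5.8), this costs $O(k\ell\,t^{-d/2})$.
- Replace each $p$ by $p^{A(x_0)}$. Since $A$ varies by $O(h)$ on the support of $f_h$, (5.5) and (5.8) bound the cost by $O(\ell^at^{-d/2})$.

What remains is formula (5.6) for the constant fields $A(x_0)$ and $H(x_0)$. Passing from the torus to $\mathbb R^d$ costs $O(e^{-c/t})$, and removing $e^{-t}$ costs $O(t\cdot t^{-d/2})$. This proves the bound for $\dot v_t$. The bound for $v_t$ follows in the same way from (5.5).

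*Step 2: long times.* We claim that for $4dh^2\le t\le k^{-2}$,
$$|v_t|+|\dot v_t|\lesssim(h/\sqrt t)^{2\rho+2}\,t^{-d/2}. \tag{5.11}$$
Lift all functions to $\mathbb R^d$, and let $O$ be the ball of radius $\sqrt t$ about $x_0$. Let $\tau\in[t/2,t]$, and suppose that $(\varphi,\dot\varphi)$ solves
$$(\partial_r+L-I)\varphi=0,\qquad(\partial_r+L-I)\dot\varphi=-\dot L\varphi\qquad\text{on }[\tau/2,\tau]\times O .$$
Rescale space by $\sqrt t$ and time by $t$. Since $k\sqrt t\le1$, (2.3) shows that the rescaled operators $L-I$ and $\dot L$ have coefficients bounded in $C^{\rho-1}$.

The interior Schauder estimate [LSU68, IV.10] bounds the parabolic $C^{\rho+1}$ norm of a solution on a smaller cylinder by its supremum plus the parabolic $C^{\rho-1}$ norm of the forcing. Apply it first to $\varphi$ and then to $\dot\varphi$. Since $f$ annihilates $\mathcal P$, Taylor's theorem gives
$$|[f_h,\varphi(\tau)]|+|[f_h,\dot\varphi(\tau)]|\lesssim(h/\sqrt t)^{\rho+1}\sup_{[\tau/2,\tau]\times O}\big(|\varphi|+|\dot\varphi|\big).$$

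The pair $(p,\dot p)$ solves this system in each space variable. Use the last estimate in $x'$, for each $x\in O$ and $\tau\in[t/2,t]$, together with (5.9). The resulting pair $([f_h,p_r(x,\cdot)],[f_h,\dot p_r(x,\cdot)])$ solves the system in $(r,x)$. A second use of the estimate proves (5.11).

The bound (5.11) also holds for $v_t^0$ and $\dot v_t^0$, for all $t\ge h^2$. This follows from their Fourier representation and $|\hat f(\xi)|\lesssim|\xi|^{m+1}$.

*Step 3: integration.* Put $q=(kh)^{-a/(2s_+)}$, so that $2\sqrt d\,h\le qh\le1/k$ when $kh$ is small. Split the time integrals at $(qh)^2$. By (5.10), the short times contribute at most a constant times
$$(kqh)^a(qh)^{2s-d}\le q^{-1/2}h^{2s-d}.$$
By (5.11) and $s<\rho+1$, the long times contribute at most a constant times
$$q^{2s-d-2\rho-2}h^{2s-d}\le q^{-1}h^{2s-d}.$$
Differentiation in $s$ inserts the factor $\log t-\Gamma'(s)/\Gamma(s)$, which multiplies these bounds by $O(\log(1/h))$. The proposition follows with $\alpha=a/(4s_+)$. ∎

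### 5.7. Proof of Proposition 2.10

*Step 1: separation.* Let $\theta_1,\theta_2\in\Theta$ satisfy $s_2-s_1\ge M_0/\log n$. Fix $\phi\in\Phi$ and $J$ as in Lemma 2.7. Take a dyadic $h$ with $M\le hN_{s_1}^{1/d}<2M$. On the span of the vectors $c_{Q,\phi}$, Lemma 2.7 gives
$$\frac{c^{\mathsf T}\Sigma_{\theta_2}c}{c^{\mathsf T}\Sigma_{\theta_1}c}\lesssim h^{2(s_2-s_1)}+\frac{\sigma^2}{nh^{2s_1}}\le e^{-M_0/(2s_+)}+\sigma^2M^{-2s_1}.$$
We have used $h\le n^{-1/(4s_+)}$ for large $n$. Fix $M$ and $M_0$ so large that (G) applies and the ratio is at most $1/8$. By (G), the span has dimension at least $c_1N_{s_1}$.

*Step 2: bracketing.* Let $\eta\in(0,1/2)$. The set $\mathcal A$ is compact in $C^{\rho'}$. By (2.2), the set $\{\theta:|s-s^\dagger|\ge M_0/\log n\}$ can be covered by $C_\eta\log n$ cells, each with a center $\theta'$ in that set, on which
$$e^{-\eta}K_{\theta'}\preceq K_\theta\preceq e^\eta K_{\theta'}.$$
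Fix a cell. Let $\tilde{\mathsf L}$ be the loss for the covariance $\tilde\Sigma=e^\eta K_{\theta'}+\sigma^2I$, and put $N'=\max(N,N_{s'})$. By Lemma 2.5, the derivative of $z\mapsto\log\det(e^zK_{\theta'}+\sigma^2I)$ is $O(N')$ for $|z|\le1$. Hence, throughout the cell,
$$\mathsf L(\theta)\ge\tilde{\mathsf L}-C\eta N'.$$

*Step 3: the probability bound.* Let $t_1,\dots,t_n$ be the eigenvalues of $\Sigma_{\theta^\dagger}^{-1}\tilde\Sigma$. Since $\Sigma_{\theta'}\preceq\tilde\Sigma\preceq2\Sigma_{\theta'}$, Step 1 and the min–max principle show that at least $c_1N'$ of them lie outside $(1/4,4)$. The Gaussian Hellinger affinity therefore satisfies
$$\mathbb E\exp\{-(\tilde{\mathsf L}-\mathsf L(\theta^\dagger))/4\}=\prod_i\Big(\frac{2\sqrt{t_i}}{1+t_i}\Big)^{1/2}\le e^{-c_2N'},$$
with $c_2$ independent of $\eta$. By Markov's inequality, $\tilde{\mathsf L}-\mathsf L(\theta^\dagger)\ge2c_2N'$ except with probability $e^{-c_2N'/2}$. Choose $\eta$ with $C\eta\le c_2$, and take a union bound over the cells. ∎

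### 5.8. Proof of Proposition 2.11

Write $\theta=(A,s)$, $\theta'=(A',s^\dagger)$ and $H=A-A'$. Take a dyadic $h$ with $M\le hN^{1/d}<2M$, where $M\ge1$, and define
$$\kappa(s)=h^{-2(s-s^\dagger)/(s-\gamma d)},\qquad F=\kappa(s)A-A'.$$
Since $h\ge n^{-1/d}$, the quantity $|\log\kappa|$ is bounded on $S_0$ independently of $M$. Also $|\kappa'|\lesssim\log n$.

We fix the constants in the following order. First choose a compact convex $\mathcal B$ containing all possible pairs $(\kappa(s)A(x),s)$. Next choose $\Phi_0$ and $J$ so that Lemmas 2.7 and 2.8 apply. Finally choose $M$ so that (G) applies. Admissibility gives $kh\le n^{-c}$ for some $c>0$.

*Step 1: removing long times.* Let $K_\theta^>$ be the contribution of $t>k^{-2}$ in (2.4) to the Gram matrix. Then
$$K_\theta^>=\Sigma_\theta^{1/2}Z_\theta^*\,\chi(L/k^2)\,Z_\theta\Sigma_\theta^{1/2},\qquad \chi(x)=\frac1{\Gamma(s)}\int_x^\infty t^{s-1}e^{-t}\,dt\lesssim e^{-x/2}.$$
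Since $\lambda_j\simeq j^{2/d}$, we have $\|\chi(L/k^2)\|_F^2\lesssim k^d$. So the matrix
$$D=W_\theta-W_{\theta'}-\Sigma^{-1/2}(K_\theta^>-K_{\theta'}^>)\Sigma^{-1/2}$$
satisfies $\|D\|_F^2\lesssim\|W_\theta-W_{\theta'}\|_F^2+k^d$.

*Step 2: testing.* Fix $\phi\in\Phi_0$. Let $\Omega$ be the matrix with columns $h^{d/2-s^\dagger}\Sigma^{1/2}c_{Q,\phi}$, indexed by the good cubes of side $h$. Lemma 2.7 gives
$$\|\Omega\|_{\rm op}^2\lesssim1+\sigma^2/(nh^{2s^\dagger})\lesssim1.$$
Let $U_Q$ and $U_Q^0$ be the quantities of Proposition 2.9 for $f=f_{Q,\phi}$ and $x_0=x_Q$. The diagonal entries of $\Omega^{\mathsf T}D\Omega$ are $h^{d-2s^\dagger}(U_Q(\theta)-U_Q(\theta'))$. Hence
$$\sum_{Q\text{ good}}\big|h^{d-2s^\dagger}(U_Q(\theta)-U_Q(\theta'))\big|^2\lesssim\|D\|_F^2. \tag{5.12}$$

*Step 3: freezing.* By homogeneity and the choice of $\kappa$,
$$h^{d-2s^\dagger}U_Q^0(\theta)=V_f(\kappa(s)A(x_Q),s),\qquad h^{d-2s^\dagger}U_Q^0(\theta')=V_f(A'(x_Q),s^\dagger).$$
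Integrate Proposition 2.9 along the segment from $\theta'$ to $\theta$, using $h^{2s}\simeq h^{2s^\dagger}$ on $S_0$. Insert the result in (5.12), sum over $\Phi_0$, and apply Lemma 2.8. This gives
$$\sum_{Q\text{ good}}\big(|F(x_Q)|^2+|s-s^\dagger|^2\big)\lesssim\|D\|_F^2+(kh)^{2\alpha}\sum_{Q\text{ good}}\big(H^\sharp(x_Q)^2+|s-s^\dagger|^2\log^2n\big). \tag{5.13}$$
Since $kh\le1$, we have $H^\sharp(x_Q)\lesssim H^\sharp(x)$ for $x\in Q$. Thus (2.3) gives $\sum_QH^\sharp(x_Q)^2\lesssim h^{-d}\|H\|_0^2$. Moreover, $\|H\|_0\lesssim\|F\|_0+|s-s^\dagger|\log n$ and $(kh)^\alpha\log n\to0$. The last term of (5.13) is therefore
$$o(1)\,h^{-d}\big(\|F\|_0^2+|s-s^\dagger|^2\big).$$

*Step 4: from good cubes to the torus.* Partition the torus into dyadic blocks of side $\ell\simeq h(\log n)^2$. By (G), at least half of the cubes in each block are good. If $x$ and $Q$ lie in the same block, (2.3) gives
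$$|F(x)|\le|F(x_Q)|+Ck\ell F^\sharp(x).$$
Square this, average over the good cubes of the block, and integrate in $x$. We obtain
$$\|F\|_0^2\le4h^d\sum_{Q\text{ good}}|F(x_Q)|^2+C(k\ell)^2\|F\|_0^2 .$$
Since $k\ell\to0$, the left side of (5.13) is at least $ch^{-d}(\|F\|_0^2+|s-s^\dagger|^2)$. We absorb the error term from Step 3 and use $h^{-d}\simeq N$. ∎

### 5.9. Proof of Proposition 2.12

The vector $\tilde y=\Sigma^{-1/2}y$ is standard normal, and
$$\mathsf L(\theta)-\mathsf L(\theta^\dagger)=\operatorname{tr}(W_\theta^{-1}-I+\log W_\theta)+\Xi(\theta),$$
where
$$\Xi(\theta)=\tilde y^{\mathsf T}(W_\theta^{-1}-I)\tilde y-\operatorname{tr}(W_\theta^{-1}-I).$$
The spectrum of $W_\theta$ lies in a fixed compact subset of $(0,\infty)$, so the first term is $\simeq\mathsf d(\theta)^2$. It suffices to show that, on an event of the stated probability, for every $\eta>0$,
$$|\Xi(\theta)|\le\eta\,\mathsf d(\theta)^2+C_\eta k^d\qquad\text{on }\mathcal A_k\times S_0. \tag{5.14}$$

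*Step 1: local entropy.* Put $\epsilon=(k^d/N)^{1/2}$. For $j\ge0$, let
$$\mathcal R_j=\{\theta\in\mathcal A_k\times S_0:\mathsf d(\theta)\le2^jk^{d/2}\}.$$
Proposition 2.11 with $A'=A_*$ gives $\|\kappa(s)A-A_*\|_0+|s-s^\dagger|\lesssim2^j\epsilon$ on $\mathcal R_j$.

For $i\ge0$, split the range of $s$ into $O(2^{i+j}\log n)$ intervals of length $2^{-i}\epsilon/\log n$. On each interval $\kappa$ varies by $O(\epsilon)$, so $A$ lies in an $L^2$ ball of radius $O(2^j\epsilon)$.

Sample a trigonometric polynomial of degree at most $k$ on the grid of mesh $1/(4k)$. Its $L^2$ norm equals the root mean square of the samples. By the de la Vallée Poussin formula and Bernstein's inequality, its $\mathsf e_k$ norm is at most a constant times the largest sample.

A volume comparison shows that, for $r\ge1$, a Euclidean ball of radius $r\sqrt q$ in $\mathbb R^q$ is covered by $(Cr)^q$ unit cubes. Apply this with $q\simeq k^d$, and recall that $k^d\ge\log n$. We find that $\mathcal R_j$ contains an $\mathsf e_k$-net $\mathcal N_{ij}$ of radius $O(2^{-i}\epsilon)$ with
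$$\log|\mathcal N_{ij}|\lesssim(1+i+j)k^d .$$

*Step 2: chaining.* The Hanson–Wright inequality [RV13] states that, for a symmetric matrix $D$ and $x>0$,
$$\mathbb P\big(|\tilde y^{\mathsf T}D\tilde y-\operatorname{tr}D|>C(\|D\|_F\sqrt x+\|D\|_{\rm op}x)\big)\le2e^{-x}.$$
At points of $\mathcal N_{0j}$, the matrix $W_\theta^{-1}-I$ has Frobenius norm $O(2^jk^{d/2})$ and operator norm $O(1)$.

For $i\ge1$, link each $\theta\in\mathcal N_{ij}$ to a nearest $\theta'\in\mathcal N_{i-1,j}$. By (2.5), the matrix $W_\theta^{-1}-W_{\theta'}^{-1}$ has Frobenius norm $O(2^{-i}k^{d/2})$ and operator norm $O(2^{-i})$.

Apply the inequality with $x=C'(1+i+j)k^d$ for a large $C'$, and take a union bound over all points, all links and all $i,j$. The total failure probability is at most $Ce^{-k^d}$. Outside this event, continuity of $\Xi$ gives, for every $j$,
$$\sup_{\mathcal R_j}|\Xi|\lesssim2^j(1+j)k^d+\sum_{i\ge1}2^{-i}(1+i+j)k^d\lesssim2^j(1+j)k^d .$$
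Given $\theta$, take the least $j$ with $\theta\in\mathcal R_j$. Then $4^jk^d\le4\mathsf d(\theta)^2+k^d$. Since $2^j(1+j)=o(4^j)$, (5.14) follows. ∎

### 5.10. Proof of Theorem 3.1

The residual $u^\dagger-u(\cdot,\theta^\dagger)$ is centered and independent of $y$. So the conditional error equals
$$\mathbb E\|u^\dagger-u(\cdot,\theta^\dagger)\|_0^2+\|u(\cdot,\hat\theta)-u(\cdot,\theta^\dagger)\|_0^2. \tag{5.15}$$

*Step 1: the first term.* At $\theta^\dagger$, the residual has covariance $L^{-s^\dagger/2}(I-ZZ^*)L^{-s^\dagger/2}$ on $L^2(w\,dx)$. Take an integer $q\simeq N$ with $q\ge2\|Z\|_F^2$. The trace of this covariance is
$$\sum_j\lambda_j^{-s^\dagger}(1-|Z^*e_j|^2)\ge\lambda_q^{-s^\dagger}(q-\|Z\|_F^2)\gtrsim N^{1-2s^\dagger/d}.$$
The first term of (5.15) is comparable to this trace.

*Step 2: a sampling inequality.* Assumption 2.1, applied to the trivial subdivision, shows that every dyadic cube of volume at least $(\log n)^2/n$ is occupied. So all cubes of some side $h$ with $h^d\simeq(\log n)^2/n$ are good. The equivalence of norms on $\mathcal P$ from Subsection 5.4 gives
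$$\int_Qv^2\lesssim h^d\operatorname{osc}_Q(v)^2+n^{-1}\sum_{x_i\in Q}v(x_i)^2.$$
Summing and using (5.4), we obtain
$$\|v\|_0^2\lesssim h^{2s}\|v\|_s^2+n^{-1}|\mathsf Ev|^2 .$$

Now let $\theta\in\mathcal A\times S_0$ and $v=L^{-s/2}(I-Z_\theta Z_\theta^*)\varphi$. Then $\|v\|_s\lesssim\|\varphi\|_0$. Also $\mathsf Ev=\sigma^2\Sigma_\theta^{-1/2}Z_\theta^*\varphi$, which has norm $\lesssim\sigma\|\varphi\|_0$. Therefore
$$\|L^{-s/2}(I-Z_\theta Z_\theta^*)\|_{\rm op}\lesssim N^{-s^\dagger/d}(\log n)^C. \tag{5.16}$$

*Step 3: the second term.* Work on the event of Theorem 2.2. Interpolation between $L^2$ and $C^\rho$ gives $\mathsf b=\mathsf b(\hat\theta-\theta^\dagger)\le n^{-c}$ for some $c>0$.

Move along the segment from $\theta^\dagger$ to $\hat\theta$. Put $a=\Sigma_\theta^{-1}y$ and $g=G_\theta\mathsf E^*a$, so that $\|g\|_0^2\simeq a^{\mathsf T}K_\theta a$. Differentiating $u(\cdot,\theta)=C_\theta\mathsf E^*a$ gives
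$$\dot u=L^{-s/2}(I-Z_\theta Z_\theta^*)Tg .$$
The derivative of $a^{\mathsf T}K_\theta a$ is $a^{\mathsf T}\dot K_\theta a-2a^{\mathsf T}K_\theta\Sigma_\theta^{-1}\dot K_\theta a$. Since $K_\theta$ and $\Sigma_\theta$ commute, (2.2) bounds its modulus by $C\mathsf b\,a^{\mathsf T}K_\theta a$.

At $\theta^\dagger$ we have $\mathbb E\,a^{\mathsf T}K_{\theta^\dagger}a=\|Z_{\theta^\dagger}\|_F^2\lesssim N$. Markov's and Grönwall's inequalities then give $\|g\|_0^2\lesssim N\log n$ along the whole segment, with probability tending to one.

Since $g$ lies in the range of $Z_\theta$, Proposition 2.6 and (5.16) yield
$$\|u(\cdot,\hat\theta)-u(\cdot,\theta^\dagger)\|_0^2\lesssim n^{-2c}(\log n)^{C}N^{1-2s^\dagger/d}.$$
Comparison with Step 1 proves the theorem with $\alpha'=c$. ∎
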